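\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}

\title[Volume preserving mean curvature flow in the sphere]{Convergence of the volume preserving mean curvature flow of convex hypersurfaces in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the volume preserving mean curvature flow deforms every smooth closed convex hypersurface of $\bS^{n+1}$ to a geodesic sphere, although, as Huisken observed in 1987, it need not preserve convexity. A Pogorelov type computation shows that the focal set cannot leave an open hemisphere, and this property takes the place of convexity. In $\bR^{n+1}$ the same method gives convergence, without a pinching assumption, for the volume preserving flows by all positive powers of a large class of curvature functions.
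\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a closed connected manifold. A family of immersions $X:M^n\times[0,T)\to\bS^{n+1}\subset\bR^{n+2}$, with images $\Sigma_t$, moves by the volume preserving mean curvature flow if
\begin{equation}\label{flow}
\partial_t X=(\mu(t)-H)\,\nu,
\end{equation}
where $\nu$ is the outer unit normal, $H=\kappa_1+\dots+\kappa_n$ is the mean curvature, and
\begin{equation}\label{mu}
\mu(t)=\frac1{|\Sigma_t|}\int_{\Sigma_t}H\,d\sigma .
\end{equation}
This is the gradient flow of the area among hypersurfaces enclosing a given volume.

\smallskip
In Euclidean space, M. Gage \cite{Ga} for $n=1$ and G. Huisken \cite{Hu} for $n\ge2$ proved that strictly convex solutions exist for all time and converge to round spheres. In the same paper Huisken pointed out that the argument breaks down in $\bS^{n+1}$, because convexity is not preserved there. Indeed, if a convex $\Sigma_0$ contains an open piece of an equator, then on that piece all principal curvatures become negative at once; see \eqref{evA}.

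\smallskip
In hyperbolic space, E. Cabezas-Rivas and V. Miquel \cite{CM} obtained convergence for horospherically convex hypersurfaces, and B. Andrews, X. Chen and Y. Wei \cite{ACW} for hypersurfaces of positive sectional curvature. In positive ambient curvature the known results are perturbative. N. Alikakos and A. Freire \cite{AF} studied hypersurfaces close to small geodesic spheres of a Riemannian manifold, and H. Xu, Y. Leng and E. Zhao \cite{XLZ} treated almost umbilical hypersurfaces of space forms.

\smallskip
Another response has been to change the flow. In \cite{GL} P. Guan and J. Li introduced a local volume preserving flow for star-shaped hypersurfaces. In \cite{CSch} E. Cabezas-Rivas and J. Scheuer worked around Huisken's obstruction by multiplying the global term by the cosine of the distance to a chosen origin, which restores the preservation of convexity. To our knowledge, it has remained open whether the original flow \eqref{flow}--\eqref{mu} converges for all convex initial data in the sphere, and even whether it stays smooth. We show that it does.

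We call $\Sigma\subset\bS^{n+1}$ \emph{convex} if it bounds a convex body contained in an open hemisphere. For $n\ge2$, this covers every closed connected hypersurface with $\kappa_i\ge0$ except the equators \cite{dCW}, and these are stationary.

\begin{theorem}[Convergence of convex hypersurfaces]\label{main}
Let $\Sigma_0\subset\bS^{n+1}$, $n\ge1$, be a smooth closed convex hypersurface. Then the solution of \eqref{flow}--\eqref{mu} starting from $\Sigma_0$ exists and is embedded for all $t\ge0$. As $t\to\infty$ it converges smoothly and exponentially to a geodesic sphere enclosing the same volume.
\end{theorem}

We deduce this from a result on a larger class, which is invariant under the flow. The \emph{focal points} of an immersion $X$ with unit normal $\nu$ are
\[
y_i=\frac{\kappa_iX-\nu}{\sqrt{1+\kappa_i^2}}\in\bS^{n+1},\qquad i=1,\dots,n .
\]
For a geodesic sphere they all coincide with the center. Given a unit vector $e\in\bR^{n+2}$, we say that $X$ is \emph{$e$-convex} if $\la y_i,e\ra>0$ on $M^n$ for all $i$. When $n=1$ we also require the orthogonal projection of the curve to $e^\perp$, which is then a regular curve, to have rotation index $\pm1$. Convex hypersurfaces are $e$-convex for a suitable $e$ (Proposition \ref{convex}). So are all $C^2$-small perturbations of geodesic spheres, equators included.

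\begin{theorem}[Focal set in a hemisphere]\label{general}
The conclusions of Theorem \ref{main} hold for every smooth closed $e$-convex hypersurface $\Sigma_0$. The center of the limit sphere lies in every open hemisphere containing the focal points of $\Sigma_0$.
\end{theorem}

The method also applies to the fully nonlinear flows
\begin{equation}\label{Fflow}
\partial_tX=(\mu(t)-F^\alpha)\,\nu,\qquad \mu(t)=\frac1{|\Sigma_t|}\int_{\Sigma_t}F^\alpha\,d\sigma,
\end{equation}
in $\bR^{n+1}$, where $F(\kappa)$ is homogeneous of degree one. J. McCoy \cite{Mc} treated the case $\alpha=1$. For $F=\sigma_k^{1/k}$ and $\alpha>1$, E. Cabezas-Rivas and C. Sinestrari \cite{CSi} proved convergence under a pinching condition. That condition was removed in \cite{Si,BS,AW21} with the help of a monotone isoperimetric quantity, which is special to $\sigma_k$. (See \cite{LWZZ} for the recent removal of pinching for the contracting $\sigma_k$-flow.) B. Andrews and Y. Wei \cite{AW18} allowed general $F$ for horospherically convex hypersurfaces of hyperbolic space, where $\kappa_i\ge1$ holds automatically. We obtain the Euclidean counterpart of their theorem.

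\begin{theorem}[Nonlinear speeds]\label{euclid}
Let $F$ be a smooth, positive, symmetric function on the positive cone, homogeneous of degree one, with $\partial F/\partial\kappa_i>0$. Assume that $F_*(r)=F(r_1^{-1},\dots,r_n^{-1})^{-1}$ is concave and tends to zero at the boundary of the cone. Then for every $\alpha>0$, the solution of \eqref{Fflow} starting from any smooth closed strictly convex hypersurface of $\bR^{n+1}$ exists for all time and converges smoothly to a round sphere.
\end{theorem}

Examples are $\sigma_k^{1/k}$ and $(\sum\kappa_i^p)^{1/p}$ with $p>0$, together with their sums and geometric means. In particular, the speed $|A|^2$ is covered.

\medskip
\textit{Discussion of the proof.} Our starting point is the work of K. Choi and P. Daskalopoulos \cite{CD} on the solitons $K^\alpha=\la X,\nu\ra$ of the Gauss curvature flow, later extended with S. Brendle \cite{BCD}. Their idea is to couple the smallest principal curvature to the position, through the function $\la X,\nu\ra\kappa_{\min}^{-1}-\frac{n\alpha-1}{2n\alpha}|X|^2$, and to control the third order terms at its maximum by a Pogorelov type computation. An upper bound $\Lambda$ for this function is the same as the tensor inequality
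\[
\Big(\Lambda+\frac{n\alpha-1}{2n\alpha}|X|^2\Big)h_{ij}-\la X,\nu\ra g_{ij}\ge0 .
\]
As $\alpha\to\infty$ the left side becomes
\[
Z_{ij}=Vh_{ij}-(\partial_\nu V)\,g_{ij},
\]
where $V=\Lambda+\frac12|X|^2$ is a function whose ambient Hessian is a multiple of the metric. We use this tensor in the sphere, along the flow, with $V=\la X,e\ra$. It is positive exactly when $\la y_i,e\ra>0$ for all $i$.

The global term moves $\Sigma_t$ through parallel hypersurfaces, and these share their focal points. For this reason $\mu$ enters the equation for $Z$ only through a multiple of $Z$. What remains is a third order term with the wrong sign. In Section \ref{sec-pog} we show that the gain in the Pogorelov type computation cancels it exactly. The points where $V=0$ need a separate argument, because $\Sigma_t$ may cross the equator $e^\perp$.

Positivity of $Z$ also means that the orthogonal projection of $\Sigma_t$ to $e^\perp\cong\bR^{n+1}$ is convex. In Section \ref{sec-tso} we use this projection to bound $\mu$, and then the curvature by the method of K. Tso \cite{Ts}. In Section \ref{sec-conv} we pass, as in \cite{CD}, from the extreme eigenvalue to the trace in order to identify the limit. Section \ref{sec-euc} contains the proof of Theorem \ref{euclid}.

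\begin{remark}[Related quantities]
S. Gao and H. Ma \cite{GM} adapted the function of \cite{CD} to solitons in a hemisphere. The hyperbolic analogue of $Z\ge0$ is the static convexity of S. Brendle and M.-T. Wang \cite{BW}, which Y. Hu and H. Li \cite{HL} showed to be preserved by certain locally constrained flows. Convex projections have been used for the curve shortening flow of space curves in \cite{MB,Su}.
\end{remark}

\section{Preliminaries}

\begin{notation}
The following conventions are in force until Section \ref{sec-euc}.
\begin{enumerate}
\item We write $g_{ij}$, $h_{ij}$ and $A=(h^i_j)$ for the metric, the second fundamental form and the Weingarten map. Thus, in $\bR^{n+2}$,
\[
\nabla_i\nabla_jX=-h_{ij}\nu-g_{ij}X,\qquad \nabla_i\nu=h_i^k\nabla_kX .
\]
We identify symmetric tensors with self-adjoint endomorphisms, and we set $\Box=\partial_t-\Delta$.
\item For a unit vector $e$ we put
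\[
V=\la X,e\ra,\qquad u=-\la\nu,e\ra,\qquad \omega=\sqrt{V^2+u^2},\qquad Z=VA+uI .
\]
Then $\nabla u=-A\nabla V$ and $|\nabla V|^2=1-\omega^2$. The eigenvalues of $Z$ are $\sqrt{1+\kappa_i^2}\,\la y_i,e\ra$.
\item We denote by $z=X-Ve$ the orthogonal projection of $X$ to $e^\perp$.
\item For a skew-symmetric matrix $R$ we put $\psi_R=\la RX,\nu\ra$. Rotations preserve volume and area, so every closed embedded hypersurface satisfies
\begin{equation}\label{flux}
\int\psi_R\,d\sigma=\int H\psi_R\,d\sigma=0 .
\end{equation}
\end{enumerate}
\end{notation}

\begin{proposition}
Along a solution of \eqref{flow}, with an arbitrary function $\mu(t)$, we have
\begin{align}
\Box X&=nX+\mu\nu,\label{evX}\\
\Box\nu&=|A|^2\nu+(2H-\mu)X,\label{evnu}\\
\Box\psi_R&=(|A|^2+n)\psi_R,\label{evpsi}\\
\Box A&=(|A|^2-n)A+2HI-\mu(A^2+I),\label{evA}\\
\Box Z&=(|A|^2I-\mu A)Z-2\nabla_{\nabla V}A.\label{evZ}
\end{align}
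\end{proposition}

\begin{proof}
We have $\Delta X=-H\nu-nX$, $\Delta\nu=\nabla H-|A|^2\nu-HX$ and $\partial_t\nu=\nabla H+(H-\mu)X$. These give \eqref{evX} and \eqref{evnu}. Equation \eqref{evpsi} follows, because $\la RX,X\ra$, $\la R\nu,\nu\ra$ and $h^{ij}\la R\nabla_iX,\nabla_jX\ra$ vanish. To get \eqref{evA}, combine
\[
\partial_tA=\nabla^2H+(H-\mu)(A^2+I)
\]
with Simons' identity $\nabla^2H=\Delta A-HA^2+(|A|^2-n)A+HI$. Finally, \eqref{evX} and \eqref{evnu} yield
\begin{equation}\label{evVu}
\Box V=nV-\mu u,\qquad \Box u=|A|^2u-(2H-\mu)V .
\end{equation}
Therefore
\begin{align*}
\Box Z+2\nabla_{\nabla V}A&=(\Box V)A+V\,\Box A+(\Box u)I\\
&=|A|^2(VA+uI)-\mu(VA^2+uA),
\end{align*}
which is \eqref{evZ}.
\end{proof}

\begin{proposition}[Convex projection]\label{proj}
Where $\omega>0$, the map $z$ is an immersion into $e^\perp$, whose metric, area element, unit normal and second fundamental form are
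\begin{equation}\label{tilde}
\tilde g=g-dV\otimes dV,\qquad d\tilde\sigma=\omega\,d\sigma,\qquad N=\frac{V\nu+uX}{\omega},\qquad\tilde h_{ij}=\frac{Z_{ij}}\omega .
\end{equation}
If $X$ is $e$-convex, then $z$ embeds $M^n$ as the boundary of a strictly convex body $K$, with outer normal $N$, contained in the closed unit ball of $e^\perp$. In particular $X$ is an embedding.
\end{proposition}

\begin{proof}
The first two formulas follow from $z=X-Ve$ and $1-|\nabla V|^2=\omega^2$. The unit vector $N$ is orthogonal to $e$ and to each $\nabla_iX$, so it is normal to $z$. Moreover $\tilde h_{ij}=-\la\nabla_i\nabla_jX,N\ra=Z_{ij}/\omega$.

If $Z>0$, then $\omega>0$ and $\tilde h>0$. For $n\ge2$, Hadamard's theorem states that a closed connected immersed hypersurface of $\bR^{n+1}$ with definite second fundamental form is embedded and bounds a convex body. For $n=1$ the same is true when the rotation index is $\pm1$.
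\end{proof}

For $a\in e^\perp$, we will use the following multiple of the support function of $K$ about $a$:
\begin{equation}\label{chi}
\chi=\omega\la z-a,N\ra=\la X-a,V\nu+uX\ra=u+\psi_R,
\end{equation}
where $Rx=\la x,a\ra e-\la x,e\ra a$. By \eqref{evpsi} and \eqref{evVu},
\begin{equation}\label{evchi}
\Box\chi=|A|^2\chi+n\psi_R-(2H-\mu)V .
\end{equation}

\begin{proposition}\label{convex}
Every smooth convex hypersurface of $\bS^{n+1}$ is $e$-convex for some $e$.
\end{proposition}

\begin{proof}
Let $\mathcal C\subset\bR^{n+2}$ be the cone over the enclosed convex body, and let $\mathcal C^*=\{b:\la b,x\ra\ge0\text{ for all }x\in\mathcal C\}$. Both cones have interior points. If their interiors were disjoint, there would be $b\ne0$ with $\la b,\cdot\ra\ge0$ on $\mathcal C$ and $\la b,\cdot\ra\le0$ on $\mathcal C^*$. Then $b\in\mathcal C^*$ and $|b|^2\le0$, which is absurd.

Let $e$ be a unit vector interior to both cones. Since $X\in\mathcal C$ and $-\nu\in\mathcal C^*$, we have $V>0$ and $u>0$. Hence $Z\ge uI>0$. The projection is injective on the hemisphere $\{V>0\}$, so for $n=1$ the curve $z$ is simple and has rotation index $\pm1$.
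\end{proof}

\section{Pogorelov type estimate for the focal set}\label{sec-pog}

In \cite{CD} the extreme eigenvalue is replaced by a smooth function chosen so as to gain third order terms. We obtain the gain by tilting the eigenvector, as in \cite[Theorem 3.2]{An}; compare also \cite{BCD}. No assumption on multiplicities is needed.

\begin{proposition}[Second derivatives at a null vector]\label{null}
Let $B\ge0$ be a smooth symmetric tensor on a Riemannian manifold. Suppose that at a point $p$ it is diagonal in an orthonormal basis $E_1,\dots,E_n$, with $B_{11}=0$. Then $\nabla_kB_{11}=0$ and $\nabla_k\nabla_kB_{11}\ge0$ at $p$, for each $k$. If in addition $\nabla_1B_{1k}=c_kB_{kk}$ at $p$ for all $k\ge2$, then
\[
\nabla_1\nabla_1B_{11}\ge2\sum_{k\ge2}c_k^2B_{kk}.
\]
\end{proposition}

\begin{proof}
Extend the basis by parallel transport along the geodesics from $p$. The first claims hold because $B_{11}$ has a minimum at $p$. Along the geodesic with initial velocity $E_1$ and parameter $s$, put $\zeta=E_1-s\sum_{k\ge2}c_kE_k$. Then $B(\zeta,\zeta)$ has a minimum at $s=0$, so
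\[
0\le\nabla_1\nabla_1B_{11}-4\sum_{k\ge2}c_k\nabla_1B_{1k}+2\sum_{k\ge2}c_k^2B_{kk}.\qedhere
\]
\end{proof}

\begin{theorem}[Confinement of the focal set]\label{pog}
Let $X$ be a smooth solution of \eqref{flow} on $[0,T)$, with an arbitrary smooth function $\mu(t)$. If $X(\cdot,0)$ is $e$-convex, then so is $X(\cdot,t)$ for every $t$. Moreover, if $\la y_i,e\ra\ge\delta>0$ on $M^n$ for all $i$ at $t=0$, then the same holds for every $t$.
\end{theorem}

\begin{proof}
While $Z>0$ the map $z$ is an immersion, so for $n=1$ its rotation index does not change. Suppose that $t_1<T$ is the first time at which $Z$ fails to be positive definite. Choose $C>0$ such that $(C+|A|^2)I-\mu A>0$ on $M^n\times[0,t_1]$, and choose $\varepsilon\in(0,1)$ such that $Z>\varepsilon I$ at $t=0$. We set
\[
\eta(t)=\varepsilon\exp(-Ct),\qquad B=Z-\eta I .
\]
There is a first time $t_0\in(0,t_1)$ at which $B$ has a null vector, say at the point $p_0$. By \eqref{evZ},
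\[
\Box B=(|A|^2I-\mu A)B+\eta\big((C+|A|^2)I-\mu A\big)-2\nabla_{\nabla V}A .
\]
Every unit null vector $E_1$ at $(p_0,t_0)$ satisfies $\la(\partial_tB)E_1,E_1\ra\le0$, and therefore
\begin{equation}\label{contra}
\Delta B_{11}<2\nabla_{\nabla V}h_{11}.
\end{equation}
We will find a null vector for which \eqref{contra} fails. We write $V_k=\nabla_kV$, and note that
\begin{equation}\label{DB}
\nabla_kB_{ij}=V\nabla_kh_{ij}+V_kh_{ij}-h_k^lV_l\,g_{ij}.
\end{equation}

\smallskip
\textit{Case 1: $V(p_0,t_0)\neq0$.} Choose an orthonormal basis of principal directions with $B_{11}=0$. Then $B_{kk}=V(\kappa_k-\kappa_1)$. By \eqref{DB}, the condition $\nabla_kB_{11}=0$ reads
\[
V\nabla_kh_{11}=(\kappa_k-\kappa_1)V_k=\frac{V_k}{V}B_{kk}.
\]
This determines the right side of \eqref{contra}:
\[
2\nabla_{\nabla V}h_{11}=2\sum_{k\ge2}\frac{V_k^2}{V^2}B_{kk}.
\]
On the other hand, for $k\ge2$, \eqref{DB} and the Codazzi equation give
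\[
\nabla_1B_{1k}=V\nabla_kh_{11}=\frac{V_k}{V}B_{kk}.
\]
Proposition \ref{null} with $c_k=V_k/V$ now yields
\[
\Delta B_{11}\ge\nabla_1\nabla_1B_{11}\ge2\sum_{k\ge2}\frac{V_k^2}{V^2}B_{kk},
\]
contrary to \eqref{contra}.

\smallskip
\textit{Case 2: $V(p_0,t_0)=0$ and $n\ge2$.} At this point $B=(u-\eta)I$, so $u=\eta$ and every vector is null. Hence $\nabla B=0$. Since $|\nabla V|^2=1-\eta^2>0$, \eqref{DB} shows that $A=\kappa I$ at the point, for some $\kappa$. Choose a unit vector $E_1$ orthogonal to $\nabla V$. Differentiating $\nabla u=-A\nabla V$ and using the Codazzi equation, we find
\[
\nabla_1\nabla_1u=-\nabla_{\nabla V}h_{11}-\kappa\nabla_1\nabla_1V .
\]
As $V=V_1=0$, it follows that
\[
0\le\nabla_1\nabla_1B_{11}=\kappa\nabla_1\nabla_1V+\nabla_1\nabla_1u=-\nabla_{\nabla V}h_{11}.
\]
Thus $\Delta B_{11}\ge0\ge2\nabla_{\nabla V}h_{11}$, again contrary to \eqref{contra}.

\smallskip
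\textit{Case 3: $V(p_0,t_0)=0$ and $n=1$.} Here $\omega(p_0,t_0)=\eta\le\varepsilon$. We claim that $\omega>0$ on $M^1\times[0,t_1]$. This case is then excluded by taking $\varepsilon<\min\omega$ at the outset.

Only the time $t_1$ is in question. Let $s$ be the arclength of $X$. For $t<t_1$ the plane curve $z$ is convex, so for a suitable orientation of $e^\perp$,
\[
\det\big(z_s(p),\,z(q)-z(p)\big)\ge0\qquad\text{for all }p,q\in M^1 .
\]
By continuity this also holds at time $t_1$. Suppose that $\omega(p_1,t_1)=0$. At that point $X_s=\pm e$, so $z_s=0$ and $z_{ss}=-\kappa\nu-X\ne0$. For each $q$ the determinant is then minimal at $p=p_1$, and differentiating it gives $\det(z_{ss}(p_1),z(q)-z(p_1))=0$. Hence $z(\cdot,t_1)$ takes values in a line. By \eqref{tilde}, $Z(\cdot,t_1)$ vanishes wherever $V\ne0$, and such points exist because $V_s(p_1,t_1)=\pm1$.

Near such a point we have $Z_s=V\kappa_s$, so \eqref{evZ} becomes the linear equation
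\[
\Box Z=(\kappa^2-\mu\kappa)Z-2V^{-1}V_sZ_s .
\]
Since $Z>0$ for $t<t_1$, this contradicts the strong maximum principle, and the claim follows.

\smallskip
We have shown that $e$-convexity is preserved. For the last assertion, let $b\in\bR^{n+2}$ with $|b|<\delta$, and put $e'=(e+b)/|e+b|$. Then $X(\cdot,0)$ is $e'$-convex; for $n=1$ we use that the rotation index depends continuously on $b$. Hence $\la y_i,e+b\ra>0$ at all points and times. Taking the infimum over $b$ gives $\la y_i,e\ra\ge\delta$.
\end{proof}

\section{Tso type estimate}\label{sec-tso}

By Theorem \ref{pog}, the projections of $\Sigma_t$ are uniformly convex. The next observation will keep them from collapsing.

\begin{proposition}[Inner ball]\label{ball}
A smooth convex body $K\subset\bR^{n+1}$ with diameter $D$ and principal curvatures at least $\delta>0$ contains a ball of radius $\delta D^2/8$.
\end{proposition}

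\begin{proof}
Let $x\in\partial K$, with outer normal $N$. By Blaschke's rolling theorem \cite[\S3.2]{Sc}, $K$ lies in the closed ball of radius $1/\delta$ centered at $x-N/\delta$. In other words, $\la x-q,N\ra\ge\frac\delta2|x-q|^2$ for all $q\in K$. If $a$ is the midpoint of a diameter $q_1q_2$, then
\[
\la x-a,N\ra\ge\frac\delta4\big(|x-q_1|^2+|x-q_2|^2\big)\ge\frac{\delta D^2}8 .
\]
So every supporting hyperplane has distance at least $\delta D^2/8$ from $a$.
\end{proof}

\begin{theorem}[Uniform curvature bound]\label{curv}
Let $X$ be the maximal solution of \eqref{flow}--\eqref{mu} with $e$-convex initial data. Then $T=\infty$, and $|\mu|$ and each $|\nabla^mA|$, $m\ge0$, are bounded uniformly in time.
\end{theorem}

\begin{proof}
All constants in this proof depend only on $\Sigma_0$ and $e$. By Theorem \ref{pog}, $\la y_i,e\ra\ge\delta>0$ on $[0,T)$. By Proposition \ref{proj}, $\Sigma_t$ is embedded and projects onto the boundary of a convex body $K_t$. The volume enclosed by $\Sigma_t$ is constant by \eqref{mu}, so the isoperimetric inequality in $\bS^{n+1}$ gives $|\Sigma_t|\ge a_0>0$.

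\smallskip
\textit{Step 1: the global term.} Since $y_i$ is a unit vector in the plane spanned by $X$ and $\nu$, we have $\delta\le\omega\le1$. The eigenvalues of $Z$ are at least $\delta\sqrt{1+\kappa_i^2}$, and $\tilde g\le g$. Hence \eqref{tilde} gives
\begin{equation}\label{unif}
\tilde h\ge\delta\tilde g,\qquad \delta|H|\le\tr Z\le\tilde H,
\end{equation}
where $\tilde H$ is the mean curvature of $\partial K_t$. The boundary area and the total mean curvature of convex bodies are monotone under inclusion \cite{Sc}, and $K_t$ lies in the unit ball. Therefore
\[
|\mu|\le\frac1{a_0\delta^2}\int_{\partial K_t}\tilde H\,d\tilde\sigma\le\frac{n|\bS^n|}{a_0\delta^2}.
\]

\smallskip
\textit{Step 2: a positive support function.} If $D$ is the diameter of $K_t$, then $|\bS^n|D^n\ge|\partial K_t|\ge\delta a_0$. By \eqref{unif} and Proposition \ref{ball}, each $K_t$ contains a ball of a fixed radius $r_0>0$. Fix $t_0\in[0,T)$, and let $a$ be the center of such a ball in $K_{t_0}$. By \eqref{evX} and $|z-a|\le2$,
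\[
\Box|z-a|^2=2\la z-a,\Box z\ra-2g^{ij}\tilde g_{ij}\ge-4(n+|\mu|)-2n\ge-C_1 .
\]
Let $\tau=3r_0^2/(4C_1)$ and $J=[t_0,t_0+\tau]\cap[0,T)$. The maximum principle gives $|z-a|\ge r_0/2$ for $t\in J$. Thus the ball of radius $r_0/2$ about $a$ stays inside $K_t$. With $c=\delta r_0/4$, the function \eqref{chi} satisfies
\[
2c\le\chi\le2\qquad\text{on }M^n\times J .
\]

\smallskip
\textit{Step 3: the curvature.} By \eqref{evA},
\[
\Box|A|^2=-2|\nabla A|^2+2(|A|^2-n)|A|^2+4H^2-2\mu(\tr A^3+H).
\]
Put $\phi=\sqrt{1+|A|^2}$. Using $|\nabla\phi|\le|\nabla A|$, Step 1 and \eqref{evchi}, we obtain
\[
\Box\phi\le|A|^2\phi+C\phi^2,\qquad\Box\chi\ge|A|^2\chi-C\phi .
\]
Let $G=\phi/(\chi-c)$, so that $cG\le\phi\le2G$. At a spatial maximum of $G$,
\[
\partial_t\log G\le\frac{\Box\phi}\phi-\frac{\Box\chi}{\chi-c}\le-\frac{c|A|^2}{\chi-c}+C\phi\le-\frac c2|A|^2+C\phi .
\]
Hence $\frac d{dt}\max G\le-c_1(\max G)^3+C$ almost everywhere on $J$, with $c_1>0$. Taking $t_0=0$, we get a bound for $|A|$ when $t\le\tau$. For any $t_0$, comparison with the ordinary differential equation gives $G\le C(1+(t-t_0)^{-1/2})$ on $J$. Taking $t_0=t-\tau$, we get a uniform bound for $|A|$ when $t\ge\tau$.

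\smallskip
Since $\mu$ is constant in space, no derivative of $\mu$ appears in the evolution of $\nabla^mA$. The standard induction (see \cite{Hu,CM}) therefore turns the bounds on $|A|$ and $|\mu|$ into time-independent bounds on all $|\nabla^mA|$. If $T$ were finite, $X(\cdot,t)$ would converge to a smooth immersion as $t\to T$, and short time existence would extend the solution.
\end{proof}

\section{Integral identity and convergence}\label{sec-conv}

We do not know in advance that a limit of the flow lies in a hemisphere, so Alexandrov's theorem is not available. We use the equation for the trace of $Z$ instead, in the manner of Jellett's classical argument for star-shaped surfaces.

\begin{proposition}[Stationary solutions]\label{cmc}
A closed $e$-convex hypersurface with constant mean curvature is a geodesic sphere.
\end{proposition}

\begin{proof}
The hypersurface is embedded by Proposition \ref{proj}, which settles the case $n=1$. Let $n\ge2$, and take $a$ in the interior of $K$, so that $\chi>0$. The hypersurface is a stationary solution of \eqref{flow} with $\mu=H$. Hence \eqref{evVu} and \eqref{evchi} become
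\[
\Delta V=Hu-nV,\qquad\Delta\chi=-|A|^2\chi-n\psi_R+HV .
\]
Since $u=\chi-\psi_R$, the function $\tr Z+n\psi_R=HV+n\chi$ satisfies
\[
\Delta(HV+n\chi)=-(n|A|^2-H^2)\chi-(n^2+H^2)\psi_R .
\]
Integrating and using \eqref{flux}, we find $\int(n|A|^2-H^2)\chi\,d\sigma=0$. So every point is umbilical.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
By Proposition \ref{convex} it suffices to prove Theorem \ref{general}. Long time existence and embeddedness were shown above. Put $f=H-\mu$ and $\mathcal E(t)=\int f^2d\sigma$. The trace of \eqref{evA} is $\Box H=(|A|^2+n)f$. Since $\partial_t\,d\sigma=-Hf\,d\sigma$ and $\int f\,d\sigma=0$, we have $\frac d{dt}|\Sigma_t|=-\mathcal E$ and
\begin{equation}\label{dE}
\mathcal E'=\int\Big(-2|\nabla f|^2+2(|A|^2+n)f^2-Hf^3\Big)d\sigma .
\end{equation}
Thus $\mathcal E$ is integrable on $[0,\infty)$, and $\mathcal E'$ is bounded by Theorem \ref{curv}. It follows that $\mathcal E\to0$.

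By Theorem \ref{curv} and the area bound, every sequence $t_j\to\infty$ has a subsequence along which $X(\cdot,t_j)$ converges smoothly, after reparametrization, to an immersion of $M^n$. The limit has constant mean curvature, and it is $e$-convex because $\la y_i,e\ra\ge\delta$. By Proposition \ref{cmc} it is an embedded geodesic sphere. Its radius $\rho\in(0,\pi)$ is determined by the enclosed volume. In particular, $f\to0$ and $|A|^2+n\to n/\sin^2\rho$ uniformly as $t\to\infty$.

We claim that for all large $t$,
\begin{equation}\label{gap}
\int|\nabla f|^2d\sigma\ge\frac{2n+1}{\sin^2\rho}\int f^2d\sigma .
\end{equation}
Otherwise, along a sequence $t_j\to\infty$, the functions $f/\sqrt{\mathcal E}$ converge weakly in $W^{1,2}$ and strongly in $L^2$ to a function $f_\infty$ on a geodesic sphere of radius $\rho$. This function has unit norm and Dirichlet energy at most $(2n+1)/\sin^2\rho$. By $\int f\,d\sigma=0$ and \eqref{flux}, it is orthogonal to the constants and to all $\psi_R$. On a geodesic sphere the $\psi_R$ are the first spherical harmonics. The next eigenvalue of $-\Delta$ is $(2n+2)/\sin^2\rho$, which is a contradiction.

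By \eqref{dE} and \eqref{gap}, $\mathcal E'\le-\mathcal E$ for large $t$. Interpolating with the bounds of Theorem \ref{curv}, we see that $f$ and all its spatial derivatives decay exponentially. Since $\partial_tX=-f\nu$ and $\partial_tg_{ij}=-2fh_{ij}$, the maps $X(\cdot,t)$ converge smoothly and exponentially to an immersion, which parametrizes a geodesic sphere of radius $\rho$. Its center is the limit of the focal points. Theorem \ref{pog} applies to every open hemisphere containing the focal points of $\Sigma_0$ (the poles of these hemispheres form a connected set, so for $n=1$ the condition on the rotation index holds for all of them). Hence the center lies in each such hemisphere.
\end{proof}

\section{Nonlinear speeds in Euclidean space}\label{sec-euc}

We normalize $F(1,\dots,1)=1$ and describe $\Sigma_t\subset\bR^{n+1}$ by its support function $v(\theta,t)$, $\theta\in\bS^n$. In this section $g$ and $\nabla$ are the metric and connection of $\bS^n$. The tensor $r=\nabla^2v+vg$ is a Codazzi tensor whose eigenvalues are the principal radii, and \eqref{Fflow} reads
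\begin{equation}\label{supp}
\partial_tv=\mu(t)+\Phi(r),\qquad\Phi=-F_*^{-\alpha}.
\end{equation}
The function $\Phi$ is increasing and concave. We put $\cP=\partial_t-\frac{\partial\Phi}{\partial r_{kl}}\nabla_k\nabla_l$, and we write $\Phi_k=\partial\Phi/\partial r_k$ when $r$ is diagonal. Let $[0,T)$ be the maximal interval on which the solution is smooth and strictly convex.

We first recall the reflection estimate of B. Chow and R. Gulliver \cite{CG}. For a unit vector $b$, let $\theta^*=\theta-2\la\theta,b\ra b$ and
\[
\ell_b(t)=\sup_{\la\theta,b\ra>0}\frac{v(\theta,t)-v(\theta^*,t)}{\la\theta,b\ra}.
\]
For every constant $\ell$, the function $v(\theta^*,t)+\ell\la\theta,b\ra$ also solves \eqref{supp}, and it agrees with $v$ where $\la\theta,b\ra=0$. By the comparison principle on a hemisphere, $\ell_b$ is nonincreasing. Since $|\theta-\theta^*|=2|\la\theta,b\ra|$, it follows that $|\nabla v|\le L$ for a constant $L$. The enclosed volume is fixed, so $|v|$ is bounded as well.

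The new ingredient is again the confinement of the focal points. If $\lambda$ is an eigenvalue of $\nabla^2v$, the corresponding focal point has squared norm $\lambda^2+|\nabla v|^2$.

\begin{proposition}[Upper bound for the radii]\label{radii}
The principal radii are bounded above on $[0,T)$ by a constant depending only on $\Sigma_0$.
\end{proposition}

\begin{proof}
Choose $m>L^2$ with $\nabla^2v<\sqrt{m-L^2}\,g$ at $t=0$. For $\varepsilon>0$ put
\[
\beta=\sqrt{m+\varepsilon t-|\nabla v|^2},\qquad B=\beta g-\nabla^2v=(\beta+v)g-r .
\]
It suffices to show that $B$ stays positive definite, and then to let $\varepsilon\to0$.

Suppose that $B$ first acquires a null vector at some point. There we diagonalize $\nabla^2v$, with eigenvalues $\lambda_k$ and $\lambda_1=\beta$, and we write $v_k=\nabla_kv$. Then $B_{kk}=\beta-\lambda_k$ and $\nabla_k\beta=-\lambda_kv_k/\beta$. From $\nabla_kB_{11}=0$ and the Codazzi equation we get, for $k\ge2$,
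\[
-\nabla_1B_{1k}=\nabla_1r_{1k}=\nabla_kr_{11}=\frac{v_k}\beta B_{kk}.
\]
Proposition \ref{null} and $\partial_tB_{11}\le0$ give
\begin{equation}\label{PB}
\cP B_{11}+2\Phi_1\sum_k\frac{v_k^2}{\beta^2}B_{kk}\le0 .
\end{equation}

We differentiate \eqref{supp} once and twice, using $\nabla_1\nabla_1r_{kk}=\nabla_k\nabla_kr_{11}+r_{kk}-r_{11}$. The global term drops out, and we obtain
\begin{align*}
\tfrac12\cP|\nabla v|^2&=\sum_k\Phi_k(v_k^2-\lambda_k^2),\\
\cP(\nabla^2v)_{11}&=\sum_k\Phi_k(2\lambda_k-\beta)+\ddot\Phi(\nabla_1r,\nabla_1r).
\end{align*}
The first identity implies
\[
\beta\,\cP\beta=\frac\varepsilon2+\sum_k\Phi_k\Big(\lambda_k^2-v_k^2+\frac{\lambda_k^2v_k^2}{\beta^2}\Big).
\]
For a symmetric matrix $W$, the second derivative of $\Phi$ is given by \cite[Theorem 5.1]{An}
\[
\ddot\Phi(W,W)=\sum_{k,l}\frac{\partial^2\Phi}{\partial r_k\partial r_l}W_{kk}W_{ll}+2\sum_{k<l}\frac{\Phi_k-\Phi_l}{r_k-r_l}W_{kl}^2,
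\]
where the quotients are read as limits if $r_k=r_l$. By concavity, the first sum and each quotient are nonpositive. Hence
\[
\ddot\Phi(\nabla_1r,\nabla_1r)\le2\sum_k(\Phi_1-\Phi_k)\frac{v_k^2}{\beta^2}B_{kk}.
\]
Substituting these relations in \eqref{PB} and multiplying by $\beta$, we arrive at
\[
0\ge\frac\varepsilon2+\sum_k\Phi_k(\beta-\lambda_k)^2\Big(1+\frac{v_k^2}{\beta^2}\Big),
\]
which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
With Proposition \ref{radii} in hand, we can follow the scheme of \cite{AW18}. The fixed volume bounds the diameter from below, so by Proposition \ref{ball} each $\Sigma_t$ encloses a ball of a fixed radius $4c>0$. Given $t_0$, place the origin at the center of such a ball. Since $\mu>0$, we have $\partial_tv\ge-v^{-\alpha}$ at a positive spatial minimum of $v$. Hence $v\ge2c$ on $[t_0,t_0+\tau]\cap[0,T)$, with $\tau>0$ independent of $t_0$.

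Let $S=F^\alpha=-\Phi$ and $\Theta=\sum_k\Phi_k$. Concavity and homogeneity give $\sum_k\partial F_*/\partial r_k\ge1$, so $\Theta\ge\alpha S^{1+1/\alpha}$. We have
\[
\cP S=(S-\mu)\Theta,\qquad\cP v=\mu-(1+\alpha)S+v\Theta .
\]
At a spatial maximum of $G=S/(v-c)$, it follows that
\[
\partial_t\log G\le(1+\alpha)G-\frac{c\,\Theta}{v-c}\le(1+\alpha)G-\alpha(cG)^{1+1/\alpha}.
\]
As in Section \ref{sec-tso}, this bounds $S$, and hence $\mu$, uniformly in time. So $F_*(r)$ has a positive lower bound, while the radii are bounded above. Since $F_*$ vanishes at the boundary of the positive cone, the radii stay in a compact subset of the cone.

We now return to the original origin. On each time interval of unit length, $v-\int\mu\,dt$ solves a concave uniformly parabolic equation with Lipschitz dependence on $t$. The Evans--Krylov and Schauder estimates give uniform bounds for all derivatives of $v$. Thus $T=\infty$.

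Let $\ell_b^\infty=\lim_{t\to\infty}\ell_b(t)$. For any sequence $t_j\to\infty$, a subsequence of $v(\cdot,t_j+\cdot)$ converges smoothly to a solution $\bar v$ of \eqref{supp}. For this solution $\ell_b$ is identically $\ell_b^\infty$, because $\ell_b$ is continuous under $C^1$ convergence. The function
\[
\bar v(\theta^*,t)+\ell_b^\infty\la\theta,b\ra-\bar v(\theta,t)
\]
is nonnegative on the hemisphere $\la\theta,b\ra\ge0$, vanishes on its boundary, and solves a linear uniformly parabolic equation. If it did not vanish identically, the strong maximum principle and the Hopf lemma would bound it from below, at a later time, by a positive multiple of $\la\theta,b\ra$. This would make $\ell_b$ smaller than $\ell_b^\infty$.

Hence the limit body is symmetric about the hyperplane $\la x,b\ra=\ell_b^\infty/2$ for every $b$. All these hyperplanes contain its centroid, so it is a ball. Its center is determined by the numbers $\ell_b^\infty$ and its radius by the volume. The limit is therefore independent of the sequence, and $\Sigma_t$ converges smoothly to a round sphere.
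\end{proof}

\end{document}
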